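\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\allowdisplaybreaks
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathcal H}
\newcommand{\CC}{\mathcal C}
\newcommand{\mm}{\mathfrak m}
\newcommand{\ep}{\varepsilon}
\newcommand{\na}{\nabla}
\newcommand{\la}{\lambda}
\newcommand{\RCD}{\mathrm{RCD}}
\newcommand{\Harm}{\mathrm{Harm}}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}

\title[Singular strata of RCD spaces]{Rectifiability and optimal volume estimates for singular strata of RCD spaces via quantitative stratification}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the $k$-th singular stratum of a noncollapsed $\RCD(K,N)$ space is $k$-rectifiable for every $k$, and we remove the loss in the exponent from the volume estimate of Antonelli, Bru\`e and Semola. This extends the structure theorem of Cheeger, Jiang and Naber from Ricci limit spaces to the synthetic setting. Both results follow from a covering estimate that holds on every $\RCD(K,N)$ space and whose constant is polynomial in the volume ratio.
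\end{abstract}

\maketitle
{\small\tableofcontents}

\section{Introduction and main results}

Let $1<N<\infty$ and let $(X,d,\mm)$ be an $\RCD(K,N)$ space, that is, an infinitesimally Hilbertian metric measure space with Ricci curvature at least $K$ and dimension at most $N$ in the synthetic sense. We assume that $\mm$ has full support and, after scaling, that $K=-(N-1)$. The space is called \emph{noncollapsed} if $\mm=\HH^N$, in which case $N$ is an integer \cite{DG18}. This paper is about the singular strata
\[
S^k=\{x\in X:\text{ no tangent cone at $x$ splits off }\R^{k+1}\},\qquad 0\le k<N,
\]
and their quantitative versions.

\begin{definition}\label{def:strata}
A ball $B_r(x)$ is $(k,\ep)$-split if its pointed Gromov--Hausdorff distance to a ball $B_r((0,z))\subset\R^k\times Z$ is less than $\ep r$, for some length space $Z$. It is $(k,\ep)$-symmetric if $Z$ can be chosen to be a metric cone with vertex $z$. We set
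\begin{align*}
S^k_{\ep,r}&=\{x: B_s(x)\text{ is not $(k+1,\ep)$-symmetric for any }s\in[r,1]\},\\
\Sigma^k_{\ep,r}&=\{x: B_s(x)\text{ is not $(k+1,\ep)$-split for any }s\in[r,1]\},
\end{align*}
and $S^k_\ep=\bigcap_{r>0}S^k_{\ep,r}$, $\Sigma^k_\ep=\bigcap_{r>0}\Sigma^k_{\ep,r}$.
\end{definition}

For noncollapsed limits of manifolds with a lower Ricci bound, J. Cheeger and T. Colding \cite{CC97} proved that $\dim_\HH S^k\le k$. Cheeger and A. Naber \cite{CN} introduced the sets $S^k_{\ep,r}$ and estimated the volume of their tubular neighborhoods, with an arbitrarily small loss in the exponent. For harmonic maps, Naber and D. Valtorta \cite{NV17,NV18} found a way to remove such a loss and to prove rectifiability at the same time. Their method has since been carried over to other equations, for instance to biharmonic maps by C.-Y. Guo, G.-C. Jiang, C.-L. Xiang and G.-F. Zheng \cite{GJXZ}. It relies on Reifenberg theorems for subsets of Euclidean space, so it does not apply directly when the space itself is singular. Using neck regions and a local entropy on the approximating manifolds, Cheeger, W. Jiang and Naber \cite{CJN} obtained the sharp volume estimate and the rectifiability of all strata for noncollapsed Ricci limits.

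Less is known without a smooth approximation. On noncollapsed $\RCD$ spaces, G. De Philippis and N. Gigli \cite{DG18} proved $\dim_\HH S^k\le k$. G. Antonelli, E. Bru\`e and D. Semola \cite{ABS} showed that $\HH^N(B_1(p))\ge v$ implies
\begin{equation}\label{eq:ABS}
\HH^N\big(T_r(S^k_{\ep,r}\cap B_1(p))\big)\le C(N,v,\ep)\,r^{N-k-\ep},
\end{equation}
where $T_r$ denotes the $r$-neighborhood. Bru\`e, Naber and Semola \cite{BNS} proved rectifiability and sharp estimates for the top stratum $k=N-1$, which corresponds to the boundary. N. Li and Naber \cite{LN} treated all strata of Alexandrov spaces. (For recent progress on the regular set, see \cite{OAI}.) This leaves the following problem.
\medskip

\textbf{Question.} \emph{On a noncollapsed $\RCD$ space, is $S^k$ $k$-rectifiable for $k\le N-2$, and does \eqref{eq:ABS} hold with the exponent $N-k$?}
\medskip

Our first theorem answers both parts.

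\begin{theorem}[Stratification of noncollapsed spaces]\label{thm:nc}
Let $(X,d,\HH^N)$ be an $\RCD(-(N-1),N)$ space with $\HH^N(B_1(p))\ge v>0$. For each $\ep>0$ there is $C=C(N,v,\ep)$ such that
\begin{equation}\label{eq:main}
\HH^N\big(T_r(S^k_{\ep,r}\cap B_1(p))\big)\le Cr^{N-k},\qquad \HH^k(S^k_\ep\cap B_r(x))\le Cr^k
\end{equation}
for all $r\in(0,1]$ and $x\in B_1(p)$. Moreover, $S^k_\ep$ and $S^k$ are $k$-rectifiable, and at $\HH^k$-almost every $x\in S^k$ every tangent cone splits off $\R^k$.
\end{theorem}

Here a set is $k$-rectifiable if it is covered, up to an $\HH^k$-null set, by countably many Lipschitz images of subsets of $\R^k$. We deduce Theorem \ref{thm:nc} from a result in which $N$ need not be an integer and $\mm$ is arbitrary.

\begin{theorem}[Stratification of general spaces]\label{thm:general}
For each $\ep>0$ there are $C,\alpha>0$, depending only on $N$ and $\ep$, such that the following holds on every $\RCD(-(N-1),N)$ space. For $p\in X$, $r\in(0,1]$ and $\Lambda\ge1$, the set
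\begin{equation}\label{eq:set}
\big\{x\in\Sigma^k_{\ep,r}\cap B_1(p):\ \mm(B_r(x))\le\Lambda r^N\mm(B_1(p))\big\}
\end{equation}
can be covered by $C\Lambda^\alpha r^{-k}$ balls of radius $r$. Moreover, the set
\[
S^k_{\rm fin}=\Big\{x\in S^k:\ \limsup_{r\to0}r^{-N}\mm(B_r(x))<\infty\Big\}
\]
is $k$-rectifiable, and at $\HH^k$-almost every point of it every tangent cone splits off $\R^k$.
\end{theorem}

In the noncollapsed case one can take $\Lambda=C(N)/v$. The estimate for $\Sigma^k_{\ep,r}$ is then polynomial in $1/v$, which to our knowledge is new even for smooth manifolds. We do not obtain an explicit value of $\alpha$.

In general some power of $\Lambda$ is necessary, and so is the restriction to points of finite density. Indeed, the half-planes of J. Pan and G. Wei \cite{PW,DHPW} are $\RCD(0,N)$ spaces that contain no line and admit dilations and translations along the boundary curve. The whole boundary curve therefore lies in $\Sigma^0_\ep$ for some $\ep>0$, while the volume condition in \eqref{eq:set} always holds with $\Lambda=Cr^{-N}$.

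To state the consequences for regularity, we use the following scale.

\begin{definition}[Regularity scale]
On a noncollapsed space, $r_\ep(x)$ is the supremum of all $r\in[0,1]$ such that, for every $s\in(0,r]$, the ball $B_s(x)$ is at pointed Gromov--Hausdorff distance less than $\ep s$ from $B_s(0)\subset\R^N$.
\end{definition}

\begin{theorem}[Regularity estimates]\label{thm:reg}
Let $X$ be as in Theorem \ref{thm:nc}, and assume that it has no boundary, that is, $S^{N-1}=S^{N-2}$. Then for all $\ep>0$ and $r\in(0,1]$,
\begin{equation}\label{eq:reg}
\HH^N\big(T_r(\{r_\ep<r\}\cap B_1(p))\big)\le C(N,v,\ep)\,r^2 .
\end{equation}
In particular $1/r_\ep\in L^2_{weak}(B_1(p))$. Moreover:
\begin{itemize}
\item[(i)] $X$ is a topological manifold outside a closed $(N-2)$-rectifiable set of locally finite $\HH^{N-2}$-measure;
\item[(ii)] the tangent cone is unique at $\HH^{N-2}$-almost every point;
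\item[(iii)] the singular set has zero $2$-capacity.
\end{itemize}
\end{theorem}

Products of $\R^k$ with a cone containing no line show that the exponents in \eqref{eq:main} and \eqref{eq:reg} are optimal. For Ricci limits, Theorems \ref{thm:nc} and \ref{thm:reg} are contained in, or follow from, \cite{CJN}.

We follow the scheme of \cite{NV17,NV18}, as organized in \cite{GJXZ}: cone splitting, an $L^2$ approximation theorem, a discrete Reifenberg theorem, and a covering by balls on which the monotone quantity drops. In place of Jones' numbers we use the min-max values $\la_k(x,r)$ of the Bochner form on harmonic functions. From \cite{CJN} we take the idea that harmonic maps to $\R^k$ can serve as charts, once one has a sharp cone splitting estimate and a nondegeneration theorem. The use of telescoping sums to control gradients of harmonic functions goes back to Jiang and Naber \cite{JN}.

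The main difference from \cite{CJN} lies in the proofs of these two ingredients. Sharp cone splitting (Proposition \ref{prop:split}) is derived from the Bishop--Gromov ratio, by an $L^1$ estimate for equations with measure data and the parallelogram identity. Nondegeneration (Theorem \ref{thm:nondeg}) is derived from the gap between $\la_k$ and $\la_{k+1}$ alone. Neither step needs an entropy, spectral theory on cones, or a lower volume bound.

\textbf{Notation.} Balls are open and $d_y=d(y,\cdot)$. Unless stated otherwise, $C$ and $c$ are positive constants that depend only on $N$ in Sections \ref{sec:pre} and \ref{sec:split}, and only on $N$ and $\ep$ afterwards.

\section{Monotonicity formula and Bochner measures}\label{sec:pre}

This section collects the known results that we use. Throughout, $X$ is an $\RCD(-(N-1),N)$ space.

\subsection{Monotonicity formula and volume cones}
Set
\[
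\Phi(x,r)=r+\log\frac{\int_0^r\sinh^{N-1}s\,ds}{\mm(B_r(x))},\qquad W(x,r)=\Phi(x,8r)-\Phi(x,r).
\]
By the Bishop--Gromov inequality \cite{St}, $\Phi(x,r)-r$ is nondecreasing in $r$. In particular $W(x,r)\ge7r$, and $\mm$ is doubling on bounded scales. We write $\Phi(x,0)$ for the limit as $r\to0$.

Pointed $\RCD(K,N)$ spaces with normalized measures form a compact class under pointed measured Gromov--Hausdorff convergence \cite{GMS,EKS}, and measures of balls pass to the limit. An $\RCD(0,N)$ space containing a line splits, as a metric measure space, into $\R$ and a factor that is a point or an $\RCD(0,N-1)$ space \cite{Gi13}. We call a point $y$ of an $\RCD(0,N)$ space a \emph{vertex} if $s^{-N}\mm(B_s(y))$ is constant in $s>0$. The space is then a metric cone with tip $y$ \cite{DG16}. These theorems give the usual cone splitting principle.

\begin{lemma}\label{lem:cone}
Let $Y$ be an $\RCD(0,N)$ space with a vertex. Then $Y=\R^j\times Z$ as a metric measure space, where the set of vertices is $\R^j\times\{z\}$ for some $z\in Z$. At every other point, every tangent cone splits off $\R^{j+1}$.
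\end{lemma}
\begin{proof}
Write $Y=\R^j\times Z$, where $Z$ contains no line, and let $(0,z)$ be a vertex. By translation, all points of $\R^j\times\{z\}$ are vertices. Two distinct tips of a metric cone lie on a line, so there are no other vertices. If $z'\ne z$, the ray from $(a,z)$ through $(a,z')$ stays in $\{a\}\times Z$. Thus $z'$ is interior to a geodesic of $Z$, and every tangent cone of $Z$ at $z'$ contains a line.
\end{proof}

The sets $\Sigma^k_{\ep,r}$ are closed, and
\begin{equation}\label{eq:union}
S^k=\bigcup_{\ep>0}\Sigma^k_\ep .
\end{equation}
The inclusion $\supset$ is clear. Conversely, if $B_{s_i}(x)$ is $(k+1,1/i)$-split with $s_i\le1$, then the scales $s_i/\sqrt i$ produce a tangent cone that splits off $\R^{k+1}$.

\subsection{Bochner measures}
The following facts hold for radii $r\le10$.
\begin{itemize}
\item[(A1)] The $L^2$ Poincar\'e inequality holds on balls, as does the Sobolev--Poincar\'e inequality with an exponent $2\chi$, where $\chi=\chi(N)>1$ \cite{Ra,HK}.
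\item[(A2)] $|\na d_y|=1$ almost everywhere, and $\Delta d_y^2$ is a Radon measure with $\Delta d_y^2\le(2N+Cd_y^2)\mm$ \cite{Gi15}.
\item[(A3)] There is a cutoff $0\le\varphi\le1$, supported in $B_{3r/2}(x)$ and equal to $1$ on $B_r(x)$, with $r|\na\varphi|+r^2|\Delta\varphi|\le C$ \cite{MN}.
\item[(A4)] If $\Delta w$ equals a constant $a$ on $B_r(x)$, then $w$ is locally Lipschitz, and on $B_{3r/4}(x)$ we have \cite{Ji}
\[
|\na w|^2\le \frac{C}{\mm(B_r(x))}\int_{B_r(x)}|\na w|^2d\mm+Ca^2r^2 .
\]
\item[(A5)] For such $w$ we have $|\na w|\in W^{1,2}_{\rm loc}$, and
\[
\Gamma_w:=\tfrac12\Delta|\na w|^2+(N-1)|\na w|^2\mm
\]
is a Radon measure satisfying $\Gamma_w\ge\frac{a^2}N\mm$ and $\Gamma_w\ge\big|\na|\na w|\big|^2\mm$ \cite{EKS,Sa,Gi18}.
\item[(A6)] For $t\le1$, the heat kernel $p_t=p_t(x,\cdot)$ satisfies \cite{JLZ}
\[
\frac{c\,e^{-d_x^2/3t}}{\mm(B_{\sqrt t}(x))}\le p_t,\qquad p_t+\sqrt t\,|\na p_t|\le\frac{Ce^{-d_x^2/5t}}{\mm(B_{\sqrt t}(x))}.
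\]
\end{itemize}
Note that $\Gamma_w$ is quadratic in $w$. When a ball of radius $r$ is rescaled to unit size, the coefficient $N-1$ in $\Gamma_w$ becomes $(N-1)r^2$.

\begin{definition}
Let $\Harm(x,r)$ be the space of functions harmonic near the closure of $B_r(x)$, modulo those constant on $B_r(x)$. On it consider the quadratic forms
\[
D_{x,r}(w)=\frac1{\mm(B_r(x))}\int_{B_r(x)}|\na w|^2d\mm,\qquad H_{x,r}(w)=\frac{r^2\,\Gamma_w(B_r(x))}{\mm(B_r(x))}.
\]
The $k$-th splitting number $\la_k(x,r)\in[0,\infty]$ is the infimum of all $\la\ge0$ such that $H_{x,r}\le\la D_{x,r}$ on some $k$-dimensional subspace.
\end{definition}

The form $D=D_{x,r}$ is positive definite and $H=H_{x,r}$ is nonnegative. By doubling and (A4),
\begin{equation}\label{eq:trivial}
\begin{gathered}
H_{x,r/2}(w)\le CH(w),\qquad D_{x,s}(w)\le CD(w)\quad(s\le r),\\
\mathrm{Lip}\big(w|_{B_{r/4}(x)}\big)\le CD(w)^{1/2}.
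\end{gathered}
\end{equation}
The Poincar\'e inequality for $|\na w|$, together with (A5), gives
\begin{equation}\label{eq:poincare}
\frac1{\mm(B_r(x))}\int_{B_r(x)}\big||\na w|^2-D(w)\big|\,d\mm\le C\sqrt{H(w)D(w)} .
\end{equation}

\section{Quantitative cone splitting}\label{sec:split}

\subsection{Sharp cone splitting principle}
On a cone, the difference of the squared distances to two vertices is a linear function. As in \cite{CC96}, we approximate squared distances by solutions of a Poisson equation. What matters below is that the bound for $H$ is \emph{linear} in the drop of $\Phi$, so that it can be summed over scales.

\begin{lemma}\label{lem:poisson}
There is $\omega_0=\omega_0(N)>0$ with the following property. Let $Y\subset B_{r/4}(x)$, and suppose that $W(y,r)\le\omega\le\omega_0$ for all $y\in Y$. Then there are functions $b_y$ on $B_{2r}(x)$, $y\in Y$, such that $g_{yz}=(b_y-b_z)/r$ is harmonic and
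\begin{gather}
D_{x,r}(g_{yz})\le C,\qquad H_{x,r}(g_{yz})\le C\omega,\label{eq:sharp}\\
g_{yz}(z)-g_{yz}(y)\ge \frac{2d(y,z)^2}{r}-C\omega^{\frac1{N+1}}r\label{eq:values}
\end{gather}
for all $y,z\in Y$.
\end{lemma}
\begin{proof}
We may assume $Y\neq\emptyset$, so that $r\le\omega$. Rescale $B_r(x)$ to unit radius and unit measure, and put $B=B_2(x)$. The Ricci lower bound is now at least $-C\omega$. For $y\in Y$ the hypothesis gives
\begin{equation}\label{eq:volpinch}
|\mm(B_s(y))-s^N\mm(B_1(y))|\le C\omega,\qquad 1\le s\le8 .
\end{equation}
In particular $B_8(y)\neq B_4(y)$, so $B_4(x)\setminus B$ contains a ball of radius $1/2$. By (A1), the Sobolev inequality $\|f\|_{2\chi}\le C\|\na f\|_2$ holds on $W^{1,2}_0(B)$. We can therefore solve
\[
\Delta b_y=2N\quad\text{in }B,\qquad e:=b_y-d_y^2\in W^{1,2}_0(B).
\]
Testing with $e$ gives $\|\na e\|_2\le C$. Hence $|\na b_y|\le C$ on $B_{3/2}(x)$ by (A4), which proves the first bound in \eqref{eq:sharp}.

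\textbf{Step 1. (The mass of $\Delta e$)} By (A2), the measure $\nu=(2N+C\omega)\mm-\Delta d_y^2$ is nonnegative on $B_9(y)$. Take a smooth $\psi\ge0$ with $\psi=1$ on $[0,4]$ and $\psi=0$ on $[8,\infty)$, and put $\zeta(s)=N\psi(s)+s\psi'(s)$. Then
\[
\nu(B)\le\int\psi(d_y)\,d\nu\le2\int\zeta(d_y)\,d\mm+C\omega=-2\int_4^8\zeta'(s)\,\mm(B_s(y))\,ds+C\omega .
\]
Since $-\int\zeta's^Nds=N\int(s^N\psi)'ds=0$, \eqref{eq:volpinch} yields $\nu(B)\le C\omega$. Thus $\Delta e$ has total variation at most $C\omega$ on $B$.

\textbf{Step 2. (An $L^1$ estimate)} We use the truncation argument of \cite{BG}. Let $f=e/\omega$, and let $f_t$ be its truncation at the levels $\pm t$. By Step 1 and approximation,
\[
\Big|\int\na f\cdot\na\phi\,d\mm\Big|\le C\|\phi\|_\infty\qquad\text{for all bounded }\phi\in W^{1,2}_0(B).
\]
Taking $\phi=f_t$ gives $\int|\na f_t|^2\le Ct$. The Sobolev inequality then gives $\mm(|f|>t)\le Ct^{-\chi}$. Hence $\int|f|\le C$ and
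\[
\int_B|\na f|\,d\mm\le C+\sum_{j\ge0}\|\na f_{2^{j+1}}\|_2\,\mm(|f|>2^j)^{1/2}\le C+C\sum_{j\ge0}2^{j(1-\chi)/2}\le C .
\]
We have shown that
\begin{equation}\label{eq:L1}
\int_B(|e|+|\na e|)\,d\mm\le C\omega .
\end{equation}
Now $|\na e|\le C$ on $B_{3/2}(x)$, and balls of radius $s\le1$ centered in $B_1(x)$ have measure at least $cs^N$. So $|e|\le C\omega^{1/(N+1)}$ on $B_1(x)$, which proves \eqref{eq:values}.

\textbf{Step 3. (The Bochner measure)} Let $\varphi$ be the cutoff of (A3) for $B_1(x)$. Since $|\na d_y^2|^2=4d_y^2$, we have $\big||\na b_y|^2-4b_y\big|\le C(|e|+|\na e|)$ on $B_{3/2}(x)$. Using $\Delta b_y=2N$ and \eqref{eq:L1}, we get
\begin{equation}\label{eq:defect}
\int\varphi\,d(\Gamma_{b_y}-4N\mm)\le\frac12\int\Delta\varphi\,\big(|\na b_y|^2-4b_y\big)\,d\mm+C\omega\le C\omega .
\end{equation}
On the other hand $\Delta(b_y+b_z)=4N$, so $\Gamma_{b_y+b_z}\ge16N\mm$ by (A5). The parallelogram identity gives
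\[
0\le\Gamma_{b_y-b_z}=2\Gamma_{b_y}+2\Gamma_{b_z}-\Gamma_{b_y+b_z}\le2(\Gamma_{b_y}-4N\mm)+2(\Gamma_{b_z}-4N\mm).
\]
Integrating $\varphi$ and applying \eqref{eq:defect} proves the second bound in \eqref{eq:sharp}.
\end{proof}

In a metric space, it is convenient to express effective spanning by counting separated points.

\begin{proposition}[Sharp cone splitting]\label{prop:split}
There is $C_*=C_*(N)$ with the following property. Let $k\ge1$ and $\gamma\in(0,1)$. Suppose that $B_{r/4}(x)$ contains more than $C_*\gamma^{1-k}$ points at mutual distance at least $\gamma r$, each satisfying $W(y,r)\le\omega$. If $\omega\le\omega_1(N,\gamma)$, then
\[
\la_k(x,r)\le C(N,\gamma)\,\omega .
\]
\end{proposition}
\begin{proof}
Apply Lemma \ref{lem:poisson} to the set $Y$ of these points, and give $\Harm(x,r)$ the norm $D^{1/2}$. If $\omega_1$ is small, then $g_{yz}(z)-g_{yz}(y)\ge d(y,z)^2/r$ for distinct $y,z\in Y$. By the Lipschitz bound in \eqref{eq:trivial}, $g_{yz}$ has norm at least $c_1\gamma$, with $c_1=c_1(N)$.

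Fix $z\in Y$. The vectors $g_{yz}$, $y\in Y$, are then $c_1\gamma$-separated and have norm at most $C$. Suppose they all lay within $c_1\gamma/4$ of a subspace of dimension at most $k-1$. Their projections would be $c_1\gamma/2$-separated, so there would be at most $C_*\gamma^{1-k}$ of them, for a suitable $C_*$. Hence we can choose $g_1,\dots,g_k$ among them, each at distance more than $c_1\gamma/4$ from the span of the preceding ones. For $a\in\R^k$ it follows that
\[
D\Big(\sum a_ig_i\Big)\ge c(N,\gamma)|a|^2,\qquad H\Big(\sum a_ig_i\Big)\le C\omega|a|^2 .\qedhere
\]
\end{proof}

\subsection{Properties of the quantitative stratum}
On the $k$-th stratum, the next splitting number is bounded below. This is a form of the almost splitting theorem; compare \cite{BNS}.

\begin{lemma}\label{lem:gap}
For each $\ep>0$ there is $\sigma=\sigma(N,\ep)\in(0,1)$ such that, if $s\le\sigma$ and $\la_{k+1}(x,s)<\sigma$, then $B_{\sigma^{1/(4N)}s}(x)$ is $(k+1,\ep)$-split. In particular,
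\begin{equation}\label{eq:gap}
\la_{k+1}(x,s)\ge\sigma\qquad\text{for }x\in\Sigma^k_{\ep,r}\text{ and }r/\sigma\le s\le\sigma .
\end{equation}
\end{lemma}
\begin{proof}
Take counterexamples with $\sigma_i\to0$. In each, choose a $D$-orthonormal basis $u_1,\dots,u_{k+1}$ of a subspace on which $H\le\sigma_iD$, vanishing at $x_i$. Rescale the distance and the functions so that the radius $\sigma_i^{1/(4N)}s_i$ becomes $1$. On every ball of fixed radius about $x_i$, the gradients are bounded by (A4). By \eqref{eq:poincare} and Bishop--Gromov, the average of $|\na u_a\cdot\na u_b-\delta_{ab}|$ over such a ball is $O(\sigma_i^{-1/4}\sigma_i^{1/2})$.

Locally uniformly convergent harmonic functions converge strongly in $W^{1,2}_{\rm loc}$ to a harmonic function \cite{AH}. A subsequence therefore converges to an $\RCD(0,N)$ space carrying $k+1$ harmonic functions with orthonormal gradients. Such a space splits off $\R^{k+1}$, by the functional form of the splitting theorem \cite{Gi13,ABS}. This is a contradiction for large $i$.
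\end{proof}

From now on $\sigma=\sigma(N,\ep)$ is fixed. The next lemma says that either few points have almost maximal $\Phi$, or $\Phi$ is almost maximal at the center.

\begin{lemma}\label{lem:dichotomy}
There is $C_\#=C_\#(N)$ such that for all $\rho,\eta\in(0,1)$ and all $\delta\le\delta_0(N,\ep,\rho,\eta)$ the following holds. Let $R\le1$ and $S\subset\Sigma^k_{\ep,r}$, and suppose $\Phi(\cdot,R)\le E$ on $S$. For $x\in S$ and $r/\delta\le t\le\delta R$, put
\[
F(x,t)=\{y\in S\cap B_{5t}(x):\ \Phi(y,\delta t)>E-\delta\}.
\]
Then at least one of the following is true:
\begin{itemize}
\item[i)] $F(x,t)$ is covered by at most $C_\#\rho^{1-k}$ balls of radius $\rho t$;
\item[ii)] $\Phi(x,t/2)>E-\eta$.
\end{itemize}
\end{lemma}
\begin{proof}
Suppose that both fail along a sequence with $\delta_i\to0$. Rescale $t_i$ to $1$ and normalize the measures. A subsequence converges to a pointed $\RCD(0,N)$ space $(Y,x_\infty)$, and the nonempty sets $F(x_i,t_i)$ converge to a compact set $F_\infty$. For $y\in F(x_i,t_i)$, the function $\Phi(y,\cdot)$ takes values in $(E_i-\delta_i,E_i]$ on $[\delta_it_i,t_i/\delta_i]$. So every point of $F_\infty$ is a vertex, and $F_\infty\subset\R^j\times\{z\}$ in the notation of Lemma \ref{lem:cone}.

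If $j\le k-1$, then $F_\infty$ is covered by $C_\#\rho^{1-k}$ balls of radius $\rho/2$, and i) holds for large $i$. Hence $j\ge k$.

If $x_\infty$ is not a vertex, then by Lemma \ref{lem:cone} some ball $B_s(x_\infty)$ with $s<1$ is $(k+1,\ep/2)$-split. For large $i$, the ball $B_{st_i}(x_i)$ is then $(k+1,\ep)$-split and $st_i\ge r_i$, which is impossible. Hence $x_\infty$ is a vertex. Translations in $\R^j$ preserve the measure, so $\Phi(x_i,t_i/2)-\Phi(y_i,t_i/2)\to0$ for $y_i\in F(x_i,t_i)$. Thus ii) holds for large $i$, a contradiction.
\end{proof}

\section{Reifenberg theorems and estimates of splitting numbers}

\subsection{$L^2$ approximation and nondegeneration}
The following elementary lemma takes the place of the $L^2$ subspace approximation theorem in \cite{NV17,GJXZ}. As there, the absence of one more symmetry turns a pinching bound into a bound on the distance from a $k$-dimensional space.

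\begin{lemma}\label{lem:approx}
Suppose $\la_{k+1}(x,r)\ge\sigma$. Let $V\subset\Harm(x,r)$ be a $k$-dimensional subspace on which $H\le\la D$, and let $\Pi$ be the $D$-orthogonal projection onto $V$. Then
\[
D(w-\Pi w)\le\frac8\sigma\big(H(w)+\la D(w)\big)\qquad\text{for all }w\in\Harm(x,r).
\]
\end{lemma}
\begin{proof}
We may assume that $\la\le\sigma/4$ and $w'=w-\Pi w\ne0$. If $H(w')\le\frac\sigma4D(w')$, then $H\le\frac\sigma2D$ on $V\oplus\R w'$, contrary to the hypothesis. Hence
\[
D(w')\le\frac4\sigma H(w')\le\frac8\sigma\big(H(w)+H(\Pi w)\big),
\]
and $H(\Pi w)\le\la D(w)$.
\end{proof}

In the next two statements we write $r_j=2^{-j}r$, $D_j=D_{x,r_j}$ and $H_j=H_{x,r_j}$.

\begin{lemma}\label{lem:telescope}
There are $C,c_2>0$, depending only on $N$, such that for $r\le1$, $J\ge0$ and $w\in\Harm(x,r)$:
\begin{itemize}
\item[(a)] $\sum_{j\ge1}H_j(w)\le CD_0(w)$;
\item[(b)] if $r\le c_2$ and $\sum_{j=0}^JH_j(w)\le c_2D_0(w)$, then $D_J(w)\ge c_2D_0(w)$.
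\end{itemize}
\end{lemma}
\begin{proof}
Rescale $B_r(x)$ to unit radius and unit measure, and assume $D_0(w)=1$. Write $B^j=B_{2^{-j}}(x)$, $H_j=H_j(w)$ and $f=|\na w|^2$. Take a cutoff $\varphi$ equal to $1$ on $B^1$ and supported in $B_{3/4}(x)$, where $f\le C$. For $0<t\le1$ put
\[
I(t)=\int\varphi\,(f-1)\,p_t\,d\mm,\qquad \beta=\int_{B^0}|f-1|\,d\mm .
\]
Then $|I|\le C$ and $|I(1)|\le C\beta$. Also $\beta\le\min\{2,C\sqrt{H_0}\}$ by \eqref{eq:poincare}. We have
\[
\varphi\,\partial_tp_t=\Delta(\varphi p_t)-2\na\varphi\cdot\na p_t-p_t\Delta\varphi .
\]
The last two terms vanish on $B^1$, so (A6) bounds them uniformly in $t$. Integrating the first term by parts, we obtain
\begin{equation}\label{eq:Iprime}
\Big|I'(t)-2\int\varphi p_t\,d\Gamma_w\Big|\le C(\beta+r^2).
\end{equation}
For $t\in[4^{-j-1},4^{-j}]$ we have $p_t\ge c/\mm(B^j)$ on $B^j$. Integrating \eqref{eq:Iprime} over $(0,1)$ proves (a).

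For (b), let $t_0=4^{-J-M}$. By (A6) we can fix $M=M(N)$ so that $X\setminus B^{J+1}$ contributes at most $1/8$ in absolute value to each of $\int p_{t_0}d\mm$ and $I(t_0)$. The upper bound in (A6) and doubling give
\[
\int_{t_0}^1p_t\,dt\le C\sum_{j=0}^{J+M}\frac{4^{-j}}{\mm(B^j)}\,\mathbf 1_{B^j}\qquad\text{on }B^0 .
\]
By \eqref{eq:trivial}, $H_j\le CH_J$ for $J<j\le J+M$. So \eqref{eq:Iprime} yields
\[
|I(t_0)|\le C\Big(\sqrt{H_0}+r^2+\sum_{j=0}^JH_j\Big)\le\frac14
\]
if $c_2$ is small. Therefore $\int_{B^{J+1}}fp_{t_0}\,d\mm\ge1/2$. Since $p_{t_0}\le C/\mm(B^J)$, this proves (b) after decreasing $c_2$.
\end{proof}

\begin{theorem}[Nondegeneration]\label{thm:nondeg}
For each integer $n\ge0$ there are $\tau_n,C_n>0$, depending only on $N,\ep,n$, with the following property. Let $r\le\tau\le\tau_n$, $J\in\{0,1,\dots,\infty\}$ and $w\in\Harm(x,r)$. Assume that
\begin{itemize}
\item[(1)] $H_0(w)\le\tau D_0(w)$, and $\la_{k+1}(x,r_j)\ge\sigma$ for all $j\le J$;
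\item[(2)] $\sum\la_k(x,r_j)\le\tau$, where the sum runs over all $j\le J$ with at most $n$ exceptions.
\end{itemize}
Then $\sum_{j\le J}H_j(w)\le C_n\tau D_0(w)$, and $D_j(w)\ge c_2D_0(w)$ for all $j\le J$.
\end{theorem}
\begin{proof}
Assume $D_0(w)=1$, so that $D_j(w)\le C$ for all $j$. Let $j\le J$ be a nonexceptional index and let $\la>\la_k(x,r_j)$. Lemma \ref{lem:approx} on $B_{r_j}(x)$ gives $w=\Pi w+w'$ with
\[
H_j(\Pi w)\le C\la,\qquad D_j(w')\le C\big(H_j(w)+\la\big).
\]
Given an integer $L$, Lemma \ref{lem:telescope}(a) provides $i\in\{1,\dots,L\}$ with $H_{j+i}(w')\le CD_j(w')/L$. Also $H_{j+i}(\Pi w)\le C^L\la$ by \eqref{eq:trivial}. Fix $L=L(N,\ep)$ large and let $\la\downarrow\la_k(x,r_j)$. We find that
\begin{equation}\label{eq:decay}
H_{j+i}(w)\le\tfrac12H_j(w)+C\la_k(x,r_j)\qquad\text{for some }1\le i\le L .
\end{equation}

Starting from $j_0=0$, define $j_{l+1}$ as long as $j_l\le J$. If $j_l$ is exceptional, put $j_{l+1}=j_l+1$. Otherwise put $j_{l+1}=j_l+i$, with $i$ as in \eqref{eq:decay}. The numbers $a_l=H_{j_l}(w)$ satisfy $a_{l+1}\le\frac12a_l+C\la_k(x,r_{j_l})$, except for at most $n$ values of $l$, where $a_{l+1}\le Ca_l$. Hence
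\[
\sum_la_l\le2(2C)^n(a_0+C\tau).
\]
Each $H_j(w)$ with $j_l\le j<j_{l+1}$ is at most $Ca_l$. This proves the first assertion. The second follows from Lemma \ref{lem:telescope}(b) when $\tau_n$ is small.
\end{proof}

A nondegenerate harmonic map separates points at which $W$ is small.

\begin{lemma}\label{lem:separate}
There are $\tau_*,c_3>0$, depending only on $N,\ep$, with the following property. Suppose that $\la_{k+1}(x,r)\ge\sigma$, that $r/8\le d(x,y)<r/4$, and that $W(x,r),W(y,r)\le\tau_*$. Let $u=(u_1,\dots,u_k)$ have components in $\Harm(x,r)$ and satisfy
\[
D(a\cdot u)\ge\tfrac12c_2|a|^2,\qquad H(a\cdot u)\le\tau_*|a|^2\qquad\text{for all }a\in\R^k .
\]
Then $|u(x)-u(y)|\ge c_3\,d(x,y)$. For $k=0$, this means that no such $y$ exists.
\end{lemma}
\begin{proof}
Let $g=g_{xy}$ be given by Lemma \ref{lem:poisson}. For small $\tau_*$ we have $g(y)-g(x)\ge r/64$. Let $a\cdot u$ be the projection of $g$ onto the span of the $u_i$. Then $|a|\le C$, and $D(g-a\cdot u)\le C\tau_*$ by Lemma \ref{lem:approx}. By \eqref{eq:trivial},
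\[
C|u(x)-u(y)|\ge a\cdot(u(y)-u(x))\ge\frac r{64}-C\sqrt{\tau_*}\,r\ge\frac r{128}.\qedhere
\]
\end{proof}

\subsection{Reifenberg theorems}
For $0\le t\le R$, we say that $x$ is \emph{$\eta$-pinched between $t$ and $R$} if
\[
\Phi(x,256R)-\Phi(x,t)\le\eta\quad\text{and}\quad\la_{k+1}(x,s)\ge\sigma\ \text{ for all positive }s\in[t,16R].
\]
This forces $255R\le\eta$. A set $\CC$ with radii $t_x$ is \emph{separated} if $d(x,y)\ge\max\{t_x,t_y\}$ for all distinct $x,y\in\CC$.

\begin{theorem}[Bi-Lipschitz charts]\label{thm:chart}
Let $k\ge1$. There is $L_0=L_0(N,\ep)$ such that for every $A\ge1$ and every $\eta\le\eta_1(N,\ep,A)$ the following holds. Let $\mu$ be a finite measure concentrated on a Borel set $\CC\subset B_R(q)$ with radii $t_x\in[0,R]$, where either $\CC$ is finite and separated or $t_x\equiv0$. Assume that
\begin{itemize}
\item[(1)] each $x\in\CC$ is $\eta$-pinched between $t_x$ and $R$, and $\la_k(q,32R)\le A\eta$;
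\item[(2)] $\mu(B_s(x))\le As^k$ for all $x\in\CC$ and $s\ge t_x$;
\item[(3)] there is a Borel set $\CC'\subset\CC$ with $\mu(\CC')\ge\mu(\CC)/2$ such that $\mu(B_s(x))\ge s^k/A$ for all $x\in\CC'$ and $t_x\le s\le R$.
\end{itemize}
Then there are a Borel set $G\subset\CC$ with $\mu(G)\ge\mu(\CC)/4$ and an $L_0$-bi-Lipschitz embedding $u\colon G\to\R^k$. If $t_x\equiv0$, then also $\la_k(x,s)\to0$ as $s\to0$ for each $x\in G$.
\end{theorem}

It will be essential that $L_0$ does not depend on $A$.

\begin{proof}
\textbf{Step 1. (Summing the splitting numbers)} Put $r_j=2^{-j}\cdot16R$ and $a_0=16^{-k}/A$. Fix $\gamma=\gamma(N,A)\in(0,1)$ with $a_0\gamma^{-k}/(2A)>C_*\gamma^{1-k}$. For $x\in\CC$, let $J(x)$ be the supremum of all $j$ with $r_j>4t_x$. For $j\le J(x)$ define
\begin{align*}
\omega_j(x)&=r_j^{-k}\int_{B_{r_j/4}(x)}W(y,r_j)\,d\mu(y),\\
e_j(x)&=r_j^{-k}\mu\big(\{y\in B_{r_j/4}(x):t_y>\gamma r_j\}\big).
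\end{align*}
Every $y\in\CC\cap B_{r_j/4}(x)$ has $t_y<r_j/4$. Moreover $\sum_{r_j>4t_y}W(y,r_j)\le3\eta$. So Fubini's theorem and (2) give
\[
\int\sum_{j\le J(x)}\omega_j\,d\mu\le3A\eta\,\mu(\CC),\qquad\int\sum_{j\le J(x)}e_j\,d\mu\le A\big(1+\log_2\tfrac1\gamma\big)\mu(\CC).
\]
Let $G$ be the set of $x\in\CC'$ at which $\sum\omega_j\le24A\eta$ and $\sum e_j\le8A(1+\log_2\frac1\gamma)$. Then $\mu(G)\ge\mu(\CC)/4$.

Fix $x\in G$, and call $j\le J(x)$ exceptional if $e_j(x)>a_0/4$. There are at most $n=n(N,A)$ such indices. By (3), $\mu(B_{r_j/4}(x))\ge a_0r_j^k$. So for nonexceptional $j$, the set
\[
Y=\{y\in\CC\cap B_{r_j/4}(x):\ t_y\le\gamma r_j,\ W(y,r_j)\le4\omega_j(x)/a_0\}
\]
has measure at least $a_0r_j^k/2$. By (2), a maximal $\gamma r_j$-separated subset of $Y$ has at least $a_0\gamma^{-k}/(2A)$ points. For small $\eta$, Proposition \ref{prop:split} gives $\la_k(x,r_j)\le C(N,A)\,\omega_j(x)$. The sum of $\la_k(x,r_j)$ over nonexceptional $j\le J(x)$ is therefore at most $C(N,A)\eta$.

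\textbf{Step 2. (The chart)} By (1), there is a $k$-dimensional subspace of $\Harm(q,32R)$ on which $H\le2A\eta D$. Let $u=(u_1,\dots,u_k)$ be a $D$-orthonormal basis of it. By \eqref{eq:trivial}, $u$ is $C(N)$-Lipschitz on $B_R(q)$. Let $x\in G$ and let $a\in\R^k$ be a unit vector. For small $\eta$, doubling and \eqref{eq:poincare} give
\[
\tfrac12\le D_{x,r_0}(a\cdot u)\le2,\qquad H_{x,r_0}(a\cdot u)\le CA\eta .
\]
By Step 1, Theorem \ref{thm:nondeg} applies with $\tau=C(N,A)\eta$. It yields
\begin{equation}\label{eq:nondeg}
D_{x,r_j}(a\cdot u)\ge\tfrac12c_2\quad(j\le J(x)),\qquad\sum_{j\le J(x)}H_{x,r_j}(a\cdot u)\le C(N,\ep,A)\,\eta\le\tau_* .
\end{equation}
Given $y\in\CC\setminus\{x\}$, choose $j\ge0$ with $r_j/8\le d(x,y)<r_j/4$. Then $r_j>4\max\{t_x,t_y\}$, so $j\le J(x)$ and $W(x,r_j),W(y,r_j)\le\eta$. Lemma \ref{lem:separate} gives $|u(x)-u(y)|\ge c_3d(x,y)$.

Finally, if $t_x=0$, then \eqref{eq:nondeg} shows that $H_{x,r_j}/D_{x,r_j}\to0$ uniformly on the span of the $u_i$. Intermediate radii are handled by doubling.
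\end{proof}

\begin{theorem}[Discrete Reifenberg]\label{thm:packing}
There are $\eta_0,C_R>0$, depending only on $N,\ep$, with the following property. Let $\CC_0\subset B_R(q_0)$ be a finite separated set with radii $t^0_x\in(0,R]$, and suppose that each $x\in\CC_0$ is $\eta_0$-pinched between $t_x^0$ and $R$. Then
\[
\sum_{x\in\CC_0}(t^0_x)^k\le C_RR^k .
\]
\end{theorem}
\begin{proof}
If $k=0$, Lemma \ref{lem:separate} shows that $\CC_0$ has at most one point. Let $k\ge1$. For $s\le R$, a \emph{packing of size $s$} is a subset $\CC\subset\CC_0$ that lies in some ball of radius $s$, together with radii $t_x\in[t_x^0,s]$ for which it is separated. Each of its points is $\eta_0$-pinched between $t_x$ and $s$. Let $M(s)$ be the maximum of $\sum t_x^k$ over packings of size $s$. The maximum is attained, and it is zero for small $s$.

We prove $M(s)\le C_Rs^k$ for $s=2^{-j}R$, by induction from small to large scales. By the induction hypothesis,
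\begin{equation}\label{eq:ind}
M(s')\le2^kC_R(s')^k\qquad\text{for all }s'\le s/2 .
\end{equation}
Let $\CC\subset B_s(q)$ be a maximizing packing of size $s$, and put $\mu=\sum_{x\in\CC}t_x^k\delta_x$. Fix $\gamma_0=\gamma_0(N)\le1/64$ with $64^kC_*\gamma_0\le1/2$. Take a maximal subset of $\CC$ with mutual distances at least $32\gamma_0s$.

\textbf{Case 1:} this subset has at most $C_*\gamma_0^{1-k}$ points. By doubling, at most $C(N)$ points of $\CC$ have $t_x>32\gamma_0s$. Applying \eqref{eq:ind} to the others gives
\[
M(s)\le C(N)s^k+C_*\gamma_0^{1-k}\,2^kC_R(32\gamma_0s)^k\le\big(C(N)+\tfrac12C_R\big)s^k .
\]

\textbf{Case 2:} it has more points. Then $\la_k(q,32s)\le C(N)\eta_0$ by Proposition \ref{prop:split}. We check the remaining hypotheses of Theorem \ref{thm:chart}.

Let $x\in\CC$ and $t_x\le s'\le s/2$. The points of $\CC\cap B_{s'}(x)$ form a packing of size $s'$, so $\mu(B_{s'}(x))\le2^kC_R(s')^k$. Covering $B_s(q)$ by balls of radius $s/2$ and counting the points with $t_x>s/2$ separately, we also get $\mu(\CC)\le C(N)C_Rs^k$. Thus (2) holds with $A=C(N)C_R$.

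Now let $t_x\le s'\le s$. Delete from $\CC$ all points of $B_{s'}(x)$ other than $x$, and replace $t_x$ by $s'$. The result is again a packing of size $s$. By maximality, $\mu(B_{s'}(x))\ge(s')^k$. Thus (3) holds with $\CC'=\CC$.

If $\eta_0\le\eta_1(N,\ep,A)$, Theorem \ref{thm:chart} provides $G$ and $u$. The Euclidean balls with centers $u(x)$ and radii $t_x/(2L_0)$, $x\in G$, are disjoint and lie in a ball of radius $3L_0s$. Hence
\[
M(s)\le4\mu(G)\le4(6L_0^2)^ks^k .
\]

The induction closes in both cases if we first choose $C_R$ large in terms of $N$ and $L_0$, and then choose $\eta_0$ small.
\end{proof}

\section{Covering lemma}

We now run the covering argument of \cite{NV18}; see also \cite[Section 5]{GJXZ}. Because Lemma \ref{lem:dichotomy} refers only to points of the stratum, the good balls can be selected by a stopping time.

\begin{lemma}[Main covering lemma]\label{lem:cover}
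There are $\delta>0$ and $C_F\ge1$, depending only on $N,\ep$, with the following property. Let $r\le R\le1$ and $S\subset\Sigma^k_{\ep,r}\cap B_R(p)$, and suppose $\Phi(\cdot,R)\le E$ on $S$. Then $S$ is a finite union of sets $S_i\subset B_{r_i}(x_i)$ with
\[
r\le r_i\le R,\qquad\sum_ir_i^k\le C_FR^k,
\]
and for each $i$ one of the following holds:
\begin{itemize}
\item[a)] $r_i=r$;
\item[b)] $\Phi(\cdot,r_i)\le E-\delta$ on $S_i$.
\end{itemize}
\end{lemma}
\begin{proof}
The constant $\rho=\rho(N,\ep)$ is fixed in Step 1. Let $\delta$ be admissible in Lemma \ref{lem:dichotomy} for $\rho$ and $\eta=\eta_0$, with $\delta\le\min\{\rho,\sigma/256\}$. If $\delta R\le r/\delta$, it suffices to cover $S$ by $C$ balls of radius $r$. So assume $\delta R>r/\delta$.

\textbf{Step 1. (Covering one ball)} Let $S'\subset S\cap B_s(q)$, where $r/\delta<s\le\delta R$. For $x\in S'$, let $t_x$ be the largest $t\in\{s,s/2,s/4,\dots\}$ such that either $t\le r/\delta$, or alternative i) of Lemma \ref{lem:dichotomy} holds at $(x,t)$. Then $t_x>r/(2\delta)$.

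If $t_x<s$, then alternative ii) holds at $(x,2t_x)$, that is, $\Phi(x,t_x)>E-\eta_0$. Since $256s\le R$, this and \eqref{eq:gap} show that $x$ is $\eta_0$-pinched between $t_x$ and $s$.

By Vitali's lemma there is a finite set $\CC\subset S'$ such that the balls $B_{t_x}(x)$, $x\in\CC$, are disjoint and the balls $B_{5t_x}(x)$ cover $S'$. At most $C(N)$ of these points have $t_x=s$. Theorem \ref{thm:packing} applies to the others, so
\[
\sum_{x\in\CC}t_x^k\le C_1s^k,\qquad C_1=C_R+C(N).
\]
We fix $\rho<1$ with $C_\#C_1\rho\le1/2$.

If $t_x\le r/\delta$, cover $B_{5t_x}(x)$ by $C$ balls of radius $r$. These give pieces of type a). If $t_x>r/\delta$, cover $(S'\cap B_{5t_x}(x))\setminus F(x,t_x)$ by $C$ balls of radius $\delta t_x$. By the definition of $F$, the resulting pieces of this set are of type b). Altogether, the pieces of types a) and b) satisfy $\sum r_i^k\le Cs^k$.

What remains of $S'$ lies in the sets $F(x,t_x)$ with $t_x>r/\delta$. By alternative i), it is covered by balls whose radii $s_l$ satisfy
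\begin{equation}\label{eq:half}
r\le s_l\le\rho s,\qquad\sum_ls_l^k\le C_\#\rho^{1-k}\sum_{x\in\CC}(\rho t_x)^k\le\tfrac12s^k .
\end{equation}

\textbf{Step 2. (Iteration)} Cover $S$ by $C$ balls of radius $\delta R$ and apply Step 1 in each. Apply it again to what remains in each ball of \eqref{eq:half} with $s_l>r/\delta$. Cover each ball with $s_l\le r/\delta$ by $C$ balls of radius $r$. The radii decrease geometrically, so the process stops. By \eqref{eq:half}, the contributions of successive generations to $\sum r_i^k$ are bounded by a geometric series with sum $C_FR^k$.
\end{proof}

\section{Proofs of main theorems}

\subsection{Proof of Theorem \ref{thm:general}}
\begin{proof}[Proof of the covering estimate]
Normalize $\mm(B_1(p))=1$. On the set \eqref{eq:set} we have
\[
-\log\Lambda-C\le\Phi(x,r)\le\Phi(x,1)\le\Phi(x,2)\le C .
\]
Apply Lemma \ref{lem:cover} with $R=1$, then again to each piece of type b), and so on. After $l$ rounds, $\sum r_i^k\le C_F^l$, and $\Phi(\cdot,r_i)\le C-l\delta$ on every piece with $r_i>r$. Such pieces are empty once $l>(2C+\log\Lambda)/\delta$. For the first such $l$ we are left with at most $C_F^lr^{-k}\le C\Lambda^\alpha r^{-k}$ balls of radius $r$, where $\alpha=\delta^{-1}\log C_F$.
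\end{proof}

\begin{proof}[Proof of rectifiability and splitting]
By \eqref{eq:union}, $S^k_{\rm fin}$ is a countable union of Borel sets of the form
\[
T=\{x\in\Sigma^k_\ep\cap B_1(p):\ \mm(B_r(x))\le\Lambda r^N\mm(B_1(p))\text{ for all }r\le1\}.
\]
The covering estimate gives $\HH^k(T)<\infty$, which settles the case $k=0$. Let $k\ge1$. By exhaustion, it suffices to prove the following: every Borel set $T'\subset T$ with $\HH^k(T')>0$ has a Borel subset of positive measure that is bi-Lipschitz to a subset of $\R^k$, and at whose points all tangent cones split off $\R^k$.

Let $A=A(N,\ep)$ be large, and let $\eta\le\min\{\eta_0,\eta_1(N,\ep,A)\}$ be small. In any metric space, a Borel set of finite $\HH^k$-measure has upper $k$-density between $2^{-k}$ and $1$ at almost all of its points \cite[2.10.19]{Fe}. Also $\Phi(x,0)$ is finite on $T$. So there are $s_0\le\sigma$ and a Borel set $T''\subset T'$ of positive measure such that
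\[
\Phi(x,s_0)-\Phi(x,0)\le\eta,\qquad\HH^k(T''\cap B_s(x))\le C(N)s^k
\]
for all $x\in T''$ and $s\le s_0$. By the density theorem for $T''$, there are $q\in T''$ and $R\le s_0/256$ such that $\CC=T''\cap B_R(q)$ has $\HH^k(\CC)\ge c(N)R^k$. Put $\mu=\HH^k|_\CC$ and $t_x\equiv0$.

We check the hypotheses of Theorem \ref{thm:chart}. Hypothesis (2) is clear. By \eqref{eq:gap}, every point of $\CC$ is $\eta$-pinched between $0$ and $R$. For small $\gamma$, the two bounds on $\mu$ show that $\CC$ contains at least $c(N)\gamma^{-k}$ points at mutual distance at least $32\gamma R$. Taking $\gamma=\gamma(N)$ in Proposition \ref{prop:split} gives $\la_k(q,32R)\le C(N)\eta$. So (1) holds.

For (3), let $U$ be the set of $x\in\CC$ with $\mu(B_s(x))<s^k/A$ for some $s\le R$. By Vitali's lemma, $U$ is covered by countably many such balls $B_{s_i}(x_i)$ for which the balls $B_{s_i/5}(x_i)$ are disjoint. Theorem \ref{thm:packing}, applied to finite subfamilies, gives
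\[
\mu(U)\le\frac1A\sum_is_i^k\le\frac{5^kC_R}{A}R^k\le\frac12\mu(\CC)
\]
when $A$ is large. So (3) holds with $\CC'=\CC\setminus U$.

Theorem \ref{thm:chart} now gives a set $G\subset T'$ of positive measure that is bi-Lipschitz to a subset of $\R^k$. For $x\in G$ we have $\la_k(x,s)\to0$. Apply Lemma \ref{lem:gap} with $k-1$ in place of $k$ and with an arbitrary $\ep'>0$. It shows that all sufficiently small balls centered at $x$ are $(k,\ep')$-split. Hence every tangent cone at $x$ splits off $\R^k$.
\end{proof}

\subsection{Proofs of Theorem \ref{thm:nc} and Theorem \ref{thm:reg}}
We use the following properties of noncollapsed spaces from \cite{DG18}. One has $\HH^N(B_r(x))\le C(N)r^N$ for $r\le2$. Under a uniform lower bound on the volume of unit balls, limits are noncollapsed and volumes converge. Tangent cones are metric cones. Finally, if a small ball has almost Euclidean volume, then all concentric balls of at most half its radius are Gromov--Hausdorff close to Euclidean balls, relative to their radii.

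\begin{proof}[Proof of Theorem \ref{thm:nc}]
We claim that there is $\ep'=\ep'(N,v,\ep)>0$ such that
\begin{equation}\label{eq:compare}
S^k_{\ep,r}\cap B_1(p)\subset\Sigma^k_{\ep',r/\ep'}\qquad\text{for }r\le\ep' .
\end{equation}
Otherwise there are spaces $X_i$, points $x_i\in S^k_{\ep,r_i}\cap B_1(p_i)$ and radii $s_i\in[ir_i,1]$ such that $B_{s_i}(x_i)$ is $(k+1,1/i)$-split. Rescale $s_i/\sqrt i$ to $1$. A subsequence converges to a noncollapsed space that splits off $\R^{k+1}$. Its tangent cones at the base point are metric cones that split off $\R^{k+1}$. So a ball of some fixed radius $t<1$ about that point is $(k+1,\ep/2)$-symmetric. For large $i$, the ball $B_{ts_i/\sqrt i}(x_i)$ is then $(k+1,\ep)$-symmetric and its radius is at least $r_i$. This contradiction proves \eqref{eq:compare}.

By Theorem \ref{thm:general} with $\Lambda=C(N)/v$ and doubling, $S^k_{\ep,r}\cap B_1(p)$ is covered by $C(N,v,\ep)r^{-k}$ balls of radius $r$. For $r>\ep'$ this follows from doubling alone. This proves the first estimate in \eqref{eq:main}, and also $\HH^k(S^k_\ep\cap B_1(p))\le C$. The second estimate follows by rescaling $B_r(x)$ to unit size, since the volume lower bound persists by Bishop--Gromov.

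Finally, $S^k_{\rm fin}=S^k$, and $S^k_\ep\subset S^k$ because tangent cones are metric cones. The remaining assertions therefore follow from Theorem \ref{thm:general}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:reg}]
We use the stability theorem of \cite{BNS}: a noncollapsed limit of noncollapsed $\RCD$ spaces without boundary has no boundary.

We claim that there is $\ep'=\ep'(N,v,\ep)$ such that, if $x\in B_1(p)$, $s\le1$ and $B_s(x)$ is $(N-1,\ep')$-split, then $r_\ep(x)\ge\sqrt{\ep'}s$. Take counterexamples with $\ep'_i\to0$ and rescale $\sqrt{\ep_i'}s_i$ to $1$. A limit is a noncollapsed $\RCD(0,N)$ space with Euclidean volume growth that splits off $\R^{N-1}$. It is therefore $\R^N$ or a half-space, and stability excludes the half-space. Volume convergence and the last property recalled above then give a contradiction for large $i$.

The claim shows that
\[
\{r_\ep<r\}\cap B_1(p)\subset\Sigma^{N-2}_{\ep',\,r/\sqrt{\ep'}}\qquad\text{for }r\le\sqrt{\ep'} .
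\]
So \eqref{eq:reg} follows from Theorem \ref{thm:general}.

(i) Let $Z_\ep$ be the closure of $\{r_\ep=0\}$. Locally it lies in a closed set $\Sigma^{N-2}_{\ep'}$. It is thus $(N-2)$-rectifiable and has locally finite $\HH^{N-2}$-measure. For $\ep\le\ep(N)$, every point with $r_\ep>0$ has a neighborhood homeomorphic to an open subset of $\R^N$, by the metric Reifenberg theorem \cite{CC97,KM}.

(ii) Outside $S^{N-2}$ the tangent cone is $\R^N$. At $\HH^{N-2}$-almost every $x\in S^{N-2}$, Theorem \ref{thm:nc} shows that every tangent cone is the product of $\R^{N-2}$ with a two-dimensional cone. By stability, the latter is a cone over a circle. The length of that circle is determined by the volume density at $x$, so the tangent cone is unique.

(iii) Let $Z=Z_\ep\cap B_{1/2}(p)$. For small $t>0$, let $\psi_t$ be the function $\log d(\cdot,Z)/\log t-1$, truncated to take values in $[0,1]$. It equals $1$ near $Z$ and vanishes outside $T_t(Z)$. Summing \eqref{eq:reg} over dyadic shells gives $\|\psi_t\|^2_{W^{1,2}}\le C/|\log t|$. So $Z$ has zero $2$-capacity. The singular set is covered by countably many such sets, which completes the proof.
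\end{proof}

\end{document}
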